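\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{lemma}{section}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbf P}
\newcommand{\bP}{\bar{\mathbf P}}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\epsilon}
\newcommand{\A}{\mathcal A}
\newcommand{\tA}{\tilde{\mathcal A}}
\newcommand{\cH}{\mathcal H}
\newcommand{\G}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\dd}{\mathbf d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fj}{\mathfrak j}
\newcommand{\ff}{\mathfrak f}
\newcommand{\la}{\lessapprox}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title[Global water waves with constant vorticity]{Two dimensional gravity water waves with constant vorticity: global solutions for data of negative mass}
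\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study deep water gravity waves on the line, with a nonzero constant vorticity and no surface tension. We prove that small, smooth and localized data generate global solutions with the linear decay rate $t^{-1/2}$, provided that their mass is negative and not too small relative to their size. We also determine the shape of the leading front. It has amplitude $1/(\sqrt t\log t)$, and to leading order it does not depend on the data.
\end{abstract}

\maketitle

\section{Introduction}

A two dimensional ideal fluid whose vorticity is initially constant keeps that vorticity for all time, and its free surface then obeys a closed system of equations. This is the simplest model for waves on a sheared current. Here we ask whether small localized disturbances of such a current exist for all time.

Without vorticity the answer is known. Wu~\cite{Wu} proved almost global existence, and Ionescu--Pusateri~\cite{IP} and Alazard--Delort~\cite{AD} proved global existence; see also \cite{HIT,ITg}. For nonzero constant vorticity, Ifrim and Tataru~\cite{IT} showed that data of size $\e$ live for a time $\e^{-2}$, and raised the question of almost global solutions for localized data. They pointed to two obstacles: there is no scaling symmetry, and cubic energy estimates are not available for the linearized equation.

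Later work revealed a third obstacle. The fastest long waves are governed by the Benjamin--Ono equation~\cite{IRTW}, and small solitary waves exist~\cite{RW}. In the Benjamin--Ono flow a soliton can emerge from arbitrarily small localized data, which is why the dispersive bounds of \cite{ITbo} are only almost global; see \cite{GGM1} for soliton resolution. Thus one should not expect global dispersive decay for all small data.

We show that a sign condition on the mass is enough to obtain it. As far as we know, this is the first global existence theorem for an open set of water waves with nonzero constant vorticity. Related recent results include low regularity well-posedness~\cite{Wan}, quasi-periodic solutions~\cite{BFM} and growth of Sobolev norms~\cite{LMMT} on the circle, and global solutions carrying two retreating point vortices~\cite{SSW}.

\subsection{Equations of motion}
The fluid fills the region $y<\eta(t,x)$ and has velocity $(cy+\varphi_x,\varphi_y)$, where $f=\varphi+i\vartheta$ is a decaying holomorphic function of $x+iy$. By scaling and reflection we take both $c$ and the gravity equal to $1$. Up to a constant, the pressure is $-\mathcal B$, with
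\[
\mathcal B=\varphi_t-\vartheta+y\varphi_x+\tfrac12|\nabla\varphi|^2+y .
\]
Let $\psi+i\theta$ be the trace of $f$ on the surface, and write $\theta=\Theta\psi$. For a flat surface $\Theta=-H$, where $H$ is the Hilbert transform, with symbol $-i\,\mathrm{sgn}\,\xi$. The kinematic condition and the condition $\mathcal B=0$ on the surface read (see \cite{Wah,IT})
\begin{equation}\label{ww}
\left\{
\begin{aligned}
&\eta_t+\fm_x=0, && \fm=\theta+\tfrac12\eta^2,\\
&\psi_t=\theta-\eta-\eta\psi_x-\tfrac12\Re\fg,\qquad && \fg=\frac{(\psi_x+i\theta_x)^2}{1+i\eta_x}.
\end{aligned}
\right.
\end{equation}
Separating the linear terms, we write this as
\[
\eta_t=|D|\psi-\partial_xn_1,\qquad \psi_t=-H\psi-\eta+n_2,
\]
\[
n_1=\theta+H\psi+\tfrac12\eta^2,\qquad n_2=\theta+H\psi-\eta\psi_x-\tfrac12\Re\fg .
\]
On the surface we also use the horizontal velocity $V=\eta+\varphi_x$, the material derivative $D_t=\partial_t+V\partial_x$, and the Taylor coefficient $a=\mathcal B_y=1+D_t\varphi_y$.

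\subsection{The linear flow and diagonalization}
As in \cite{IT}, $\P=\frac12(I-iH)$ is the projection to negative frequencies, $\bP=I-\P$, and functions in the range of $\P$ are called holomorphic. On such functions we write $k=|D|=i\partial_x$. The dispersion relation $\tau^2+\tau=k$ has two branches,
\[
\tau_\pm(k)=-\tfrac12\pm\sqrt{\tfrac14+k},\qquad \tau_\pm'=\frac1{2\tau_\pm+1}.
\]
For $j=\pm$ we set
\begin{equation}\label{diag}
u_j=\frac{2(i\P\eta+\tau_j\P\psi)}{2\tau_j+1},\qquad U_j=(\tau_j+1)u_j ,
\end{equation}
and we write $u=(u_+,u_-)=\mathbf D(\eta,\psi)$. Then
\[
\psi=\Re\sum u_j,\qquad \eta=\Im\sum U_j,\qquad \psi_x=\Im\sum\tau_jU_j .
\]
The linear flow is $u_t=\Lambda u$ with $\Lambda=\mathrm{diag}(i\tau_j)$. It commutes with $L=\mathrm{diag}(x-t\tau_j')$. The nonlinear terms depend only on $U$. For $z=u_+/2i$ we have
\begin{equation}\label{zeq}
z_t-i\tau_+z=-J_x,\qquad J=\frac1{2\tau_++1}\Big(\P n_1-\frac{1}{\tau_++1}\P n_2\Big).
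\end{equation}
Since $\tau_-(0)=-1$, the nonlinear terms in the equation for $U_-$ are also derivatives. The fastest waves are the long waves on the plus branch. They form a \emph{front} at $x=t$, of width $\sqrt t$.

\subsection{The main results}

\begin{theorem}\label{t:global}
There exist $N$, $\kappa>0$ and $\e_0>0$ with the following property. Assume that $\e\le\e_0$ and
\begin{equation}\label{data}
\|\jb x\eta_0\|_{H^N}+\|\jb x\psi_0\|_{H^N}\le\e,\qquad M:=\int\eta_0\,dx\le-\e^{1+\kappa}.
\end{equation}
Then the solution to \eqref{ww} with data $(\eta_0,\psi_0)$ is global, and
\[
\|(\eta,\psi)(t)\|_{H^{N-2}}\lesssim\e\jb t^{C\e^2},\qquad
\|(\eta,\psi_x,\theta_x)(t)\|_{W^{2,\infty}}\lesssim\e\jb t^{-1/2}.
\]
\end{theorem}

In particular, the theorem applies to all small positive multiples of any Schwartz datum with negative mass. Our second result describes the solutions. It involves the Fresnel integral
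\[
E(X)=i\int_0^\infty e^{-ikX-ik^2}\,dk,\qquad \cE(X)=\int_0^XE .
\]

\begin{theorem}\label{t:front}
For the solutions in Theorem~\ref{t:global}, $t|U_\pm(t,vt)|^2$ has a limit as $t\to\infty$ for each $v\neq1$. There is also a real number $\mu_\infty=\frac{2\pi}{|M|}(1+O(\e^\kappa))$ such that, for $t\ge\e^{-1/4}$ and $|X|\le t^\kappa$,
\[
\sqrt t\,\eta(t,t+\sqrt tX)=2\Re\frac{E(X)}{\frac\pi8-i\mu_\infty-\frac i4\log t+\frac i2\cE(X)}+O(t^{-\kappa}).
\]
In particular,
\[
\lim_{t\to\infty}\sqrt t\,\log t\ \eta(t,t+\sqrt tX)=-8\int_0^\infty\cos(kX+k^2)\,dk .
\]
\end{theorem}

A linear solution would have amplitude $|M|/\sqrt t$ at the front, so the nonlinearity there is never negligible. For the Benjamin--Ono equation itself, a universal front of this kind was recently found for a class of generic data by Gassot, G\'erard and Miller~\cite{GGM2}, using complete integrability.

The formula also explains the sign condition. For $M>0$ the two large terms in the denominator would cancel near $\log t=8\pi/M$, and we expect a solitary wave to emerge at that time. We prove nothing about this case. We also do not study the phase of the solution along rays.

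\subsection{Outline of the paper}
The proof is a bootstrap argument for the decay of $U$, in four steps.

\medskip
(i) \emph{The normal form analysis and the linearized equation, in Sections~\ref{s:nf} and~\ref{s:lin}.} We bound the linearized flow on a dyadic time interval, in a norm which depends on the interval. Symplectic duality and interpolation then give the growth $t^{C\e}$ in a fixed norm.

\medskip
(ii) \emph{A substitute for scaling, in Section~\ref{s:Z}.} The vector field $Z=(t+x)\partial_t+2x\partial_x$ generates a symmetry of the linear flow. It combines the scaling field with the field $x\partial_t$, which appears in \cite{Wu}. For the nonlinear flow it produces quadratic errors, but these carry no weights.

\medskip
(iii) \emph{The bounds along rays, in Section~\ref{s:rays}.} Away from the front the solution is a modulated plane wave. As in \cite{ITg} we follow its amplitude along rays, but we use the local conservation of momentum instead of an asymptotic equation.

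\medskip
(iv) \emph{The front, in Section~\ref{s:front}.} We localize a conservation law found in \cite{ITbo} for the Benjamin--Ono equation. It forces the front to lie close to an explicit one parameter family.

\medskip
In Section~\ref{s:proofs} we determine the parameter by matching (iii) with (iv). The Appendix contains the results from \cite{IT} that we use, and the expansion of $\Theta$.

\section{The normal form analysis}\label{s:nf}

\subsection{The bootstrap assumption}
By time reversal it suffices to consider $t\geq0$. We work on an interval $[0,T_{max}]$ where
\begin{equation}\label{boot}
\|U(t)\|_{W^{K,\infty}}\le C_0\e\jb t^{-1/2}.
\end{equation}
The constants are chosen in this order: $K$ and $C_0$ large and $\beta$ small, then $\delta\ll\beta$, then $N\gg1/\delta$, and finally $\e_0$. Implicit constants may depend on all of them except $\e_0$. We write
\[
A\la B\quad\text{or}\quad A=O^*(B)\qquad\text{if}\qquad |A|\lesssim\jb t^{C\delta}B,
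\]
with $C$ independent of $\delta$ and $N$. We denote smooth cutoffs in $|\xi|$ by $S_{<k}$, $S_{>k}$ and $S_{[k,k']}$. The dyadic time intervals are $I_T=[T-1,2T-1]\cap[0,T_{max}]$, $T\ge1$.

Lemma~\ref{l:energy} gives
\begin{equation}\label{HN}
\|U(t)\|_{H^{N-2}}\lesssim\e\jb t^{C\e^2}.
\end{equation}
Hence the frequencies above $t^\delta$ contribute $O(\e t^{-10})$ to all the unweighted norms of $U$ used below. We neglect them in estimates of the type $\la$, which therefore tolerate any fixed number of derivatives. The Fourier transform of $U(0)$ is bounded and $(\partial_t-\Lambda)U$ is a derivative, so Duhamel's formula gives
\begin{equation}\label{low}
\|S_{<k}U(t)\|_{L^2}\la\e k\,t^{1/2},\qquad k\ge1/t,\quad t\ge1 .
\end{equation}

By a \emph{multiplier} we mean an operator $m(k)$ acting on holomorphic functions, where $m$ is smooth on $[0,\infty)$ with derivatives of polynomial growth. When needed, we extend its symbol smoothly across $k=0$. Thus multipliers are bounded in $L^\infty$ with a loss of derivatives, but with no logarithmic loss. The same is true for $\partial_x\P$.

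\subsection{The resonance analysis}
We consider translation invariant, real bilinear operators $B(g,h)$ whose inputs and output are pairs of holomorphic functions indexed by $\pm$. Each term of $B$ is obtained by applying $\P$ to a bilinear Fourier multiplier, which acts on a component of $g$ or $\bar g$ and on a component of $h$ or $\bar h$. We call $B$ \emph{regular} if its symbols $b(\xi_1,\xi_2)$ are smooth, with derivatives of polynomial growth. It has \emph{order} $l$ if
\[
|\partial_1^{n}\partial_2^{n'}b|\lesssim\jb{\xi_1}^{C(n,n')}\jb{\xi_2}^{l-n'} .
\]
Only the values of $b$ in a closed sector matter, and we define symbols there and then extend them. An operator of order zero maps $W^{C,\infty}\times L^2$ into $L^2$. Without the projection, a regular operator maps $W^{C,\infty}\times W^{C,\infty}$ into $L^\infty$. Only finitely many such bounds are used, and this fixes $K$.

Each term couples three waves, with absolute frequencies $k_1+k_2=k_3$. Wave $3$ is the output if both inputs are holomorphic, and it is the holomorphic input otherwise. Let $\tau_1,\tau_2,\tau_3$ be the time frequencies on the respective branches. The operation
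\[
\dd B(g,h)=B(\Lambda g,h)+B(g,\Lambda h)-\Lambda B(g,h)
\]
multiplies the symbol by $\pm i\Phi$, where $\Phi=\tau_1+\tau_2-\tau_3$. The dispersion relation gives (compare \cite[Section 2]{IT})
\begin{equation}\label{Phi}
\Phi\cdot(\tau_1+\tau_2+\tau_3+1)=2\tau_1\tau_2 .
\end{equation}
We call the edge $k_1=0$ of a sector \emph{resonant} if wave $1$ is on the plus branch and the other two waves share a branch. The same definition applies to $k_2=0$. The restriction of a symbol to a resonant edge is a \emph{residue}. It is an input or an output residue, according to which wave has frequency zero. When both inputs are built from $u$, we symmetrize before taking residues.

\begin{lemma}\label{l:div}
The residues of $\dd B$ vanish. Conversely, if $B$ is regular and its residues vanish, then $B=\dd B^\sharp$ with $B^\sharp$ regular. If $B$ has order $0$ then so does $B^\sharp$, and its terms with the second input and the output on different branches have order $-\frac12$.
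\end{lemma}

\begin{proof}
$\Phi$ vanishes on resonant edges. For the converse, by \eqref{Phi} we must divide the product $b\cdot(\tau_1+\tau_2+\tau_3+1)$ by $\tau_1\tau_2$. Now $\tau_-\le-1$ and $\tau_+=k/(\tau_++1)$. If wave $1$ is a plus wave, then the product vanishes on $k_1=0$. Indeed, $b$ vanishes if this edge is resonant, and otherwise the second factor vanishes because $\tau_++\tau_-=-1$. The same holds for wave $2$, so the quotient is smooth. The orders can be read off from \eqref{Phi}.
\end{proof}

\subsection{The model operator}
Nonzero residues are what makes the normal form in \cite{IT} unbounded at low frequency. We will keep them in the equation, in a skew-adjoint form. Fix a real, even, smooth function $d(\xi)$ which vanishes near $0$ and equals $|\xi|^{1/4}$ for large $\xi$. On the branch $j=\pm$ define
\[
\tA=-V\partial_x-(\bP V)_x+ij\,d(D)(\sqrt a-1)d(D),\qquad \A=\P\tA .
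\]
The first two terms equal $-(\P V)\partial_x-\partial_x\circ(\bP V)$. Thus $\A$ is skew-adjoint on holomorphic $L^2$ functions. Its part $\A_1$ which is linear in $U$ is regular, and its symbol vanishes when the second input or the output has frequency zero.

A plus wave of frequency zero is a constant elevation $\eta$, with $V=\eta$, $a=1$ and $\Theta=-H$. The corresponding residue of $\A_1$ is therefore $-\eta\partial_x$. Linearizing \eqref{ww} at a constant elevation gives the same operator.

\begin{lemma}\label{l:zeta}
a) For each diagonal multiplier $m$ there is a function $\zeta_m$, not necessarily holomorphic, such that $\|\zeta_m-mU\|_{W^{10,\infty}}\lesssim\e^2\jb t^{-1}$ and
\[
(\partial_t-\Lambda-\tA)\zeta_m=\partial_x\bP g_2+g_3,\qquad \|g_l\|_{L^\infty}\lesssim\e^l\jb t^{-l/2}.
\]
b) There is a holomorphic function $\zeta^0=u+B(U,u)$, with $B$ regular, such that
\[
\|(\partial_t-\Lambda-\A)\zeta^0\|_{L^2}\lesssim\e^2\jb t^{-1}\|u\|_{H^K}.
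\]
In particular, $\|u(t)\|_{L^2}\lesssim\e\jb t^{C\e^2}$.
\end{lemma}

\begin{proof}
a) Let $Q(U,U)$ be the quadratic part of $(\partial_t-\Lambda-\A)mU$. Its input residues vanish by the preceding remarks, and all its symbols vanish at output frequency zero. Write $Q=-\dd B$, and set $\zeta_m=mU+\tilde B(U,U)$, where $\tilde B$ is $B$ without the projection.

The quadratic part of $(\partial_t-\Lambda-\tA)\zeta_m$ is then antiholomorphic. It comes from $\dd\tilde B$ and from $\tA$. Both have smooth symbols which vanish at output frequency zero, so it has the form $\partial_x\bP g_2$. The terms of higher order are bounded by Lemma~\ref{l:exp}. Omitting the projection is what avoids a logarithmic loss in $g_3$.

b) The quadratic part of $(\partial_t-\Lambda-\A)u$ is regular in $(U,u)$. Since $\tau_++1$ is invertible, we may symmetrize the terms with two plus inputs, and put the plus input first in the terms with one. The residues then vanish as above, and we apply Lemma~\ref{l:div}. The last claim follows from skew-adjointness, \eqref{HN} and Gronwall's inequality.
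\end{proof}

The next lemma allows us to remove residues by multiplying with an antiderivative. This is in the spirit of Tao's gauge transformation~\cite{Tao}. Let $Y$ be a holomorphic function, viewed as a plus wave, and let $Y^\sharp$ be $Y$ or $\bar Y$. Applying $\dd$ to the bilinear operator $\P[Y^\sharp mU]$ defines an operator $C_m(U,Y_x^\sharp)$.

Its symbol is a constant multiple of $m\Phi/k_Y$, so it is regular of order zero. Its only nonzero residue is at $k_Y=0$, where it acts as
\begin{equation}\label{resC}
Y^\sharp_x\cdot(\tau_j'-1)m_jU_j .
\end{equation}
Note that $\tau_-'-1$ never vanishes, while $\tau_+'-1$ has only a simple zero at $k=0$.

\begin{lemma}\label{l:Y}
Let $t\in I_T$, and assume that
\[
\|Y_x\|_{L^2}+T^{-1/2}\|Y\|_{L^2}+T^{1/2}\|(\partial_t-i\tau_+)Y\|_{L^2}\le A .
\]
Then $\|\P[Y^\sharp\zeta_m]\|_{L^2}\lesssim\e A$, and
\[
(\partial_t-\Lambda-\A)\P[Y^\sharp\zeta_m]=C_m(U,Y^\sharp_x)+O_{L^2}(\e A/T).
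\]
\end{lemma}

\begin{proof}
The first bound is clear. Dropping the indices, the left side of the identity equals
\[
\P\big[(Y_t-[\Lambda,Y])\zeta\big]+\P[Y\partial_x\bP g_2]+\P[Yg_3]-\P[\tA,Y]\zeta+\P\tA\bP[Y\zeta].
\]
The commutator of $Y$ with a smooth multiplier is a regular expression in $Y_x$. Hence the first term is $C_m(U,Y_x)$ up to an acceptable error, and the fourth term is acceptable. The second is bounded by \eqref{com}, and the third by $\|Y\|_{L^2}\|g_3\|_{L^\infty}$.

In the last term, $(\bP V)_x$ makes no contribution because of the projections, and $d(D)$ contains a derivative. So this term is bounded by $\e T^{-1/2}\|\partial_x\bP[Y\zeta]\|_{L^2}$. That norm is $O(\e T^{-1/2}A)$, by \eqref{com} for the holomorphic part $mU$ and directly for $\zeta-mU$.
\end{proof}

\section{The linearized equation}\label{s:lin}

\subsection{Computing the linearization}
Let $\sigma=s_x$ be the variation of $\eta$, and let $r+ir^*$ be the trace of the variation of $f$. Thus $r$ is the usual good unknown~\cite{Lan}, and $r^*=\Theta r$. Varying the equations $\eta_t+\fm_x=0$ and $\mathcal B=0$ we obtain
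\begin{equation}\label{lin}
D_ts+r^*=0,\qquad D_tr-r^*+a\sigma=0 .
\end{equation}
We set $w=\mathbf D(\sigma,r)$. The Dirichlet to Neumann map $-\partial_x\Theta$ is symmetric. It follows that the flow of \eqref{lin} preserves the symplectic form
\[
\omega(w,\tilde w)=\int\sigma(\tilde s+\tilde r)+r_x\tilde s\,dx
=\sum_j\Im\int\omega_j(k)w_j\,\overline{\tilde w_j}\,dx,\qquad
\omega_j=\frac{(\tau_j+1)(2\tau_j+1)}{2\tau_j}.
\]
Near $k=0$ we have $|\omega_\pm|\approx k^{\mp1}$, and for large $k$ we have $|\omega_\pm|\approx k^{1/2}$. We use three norms,
\[
\|w\|_{\omega}^2=\sum_j\||\omega_j|^{1/2}w_j\|_{L^2}^2,\qquad
\|w\|_{\cH}=\|w\|_\omega+\|w_-\|_{H^{1/4}},
\]
\[
\|w\|_{T}^2=\|w\|_{H^{1/4}}^2+T^{-1}\|\partial_x^{-1}w_+\|_{L^2}^2 .
\]
Note that $\|w\|_{H^{1/4}}\lesssim\|w\|_\cH$.

\subsection{The long time estimate}

\begin{proposition}\label{p:lin}
The solutions to \eqref{lin} satisfy
\[
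\|w(t')\|_\cH\le(1+C\e)\|w(t)\|_\cH,\qquad t,t'\in I_T .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: reduction to the model operator.} Let $h=(\sqrt a\,\sigma,r)$. Then
\[
D_th=\sqrt a\,(|D|h_2,\,-h_1-Hh_2)+\mathcal Rh .
\]
Here $\mathcal R$ is built from $D_ta$, $V_x$, $(\sqrt a-1)H$ and the smoothing operator $\Theta+H$, and it is bounded in $H^{-1/4}\times H^{1/4}$.

Set $w^\flat=\jb D^{1/4}\mathbf Dh$. We commute $\jb D^{1/4}\mathbf D$ with $V\partial_x$ and with $\sqrt a$, and replace $(\sqrt a-1)\tau_j$ by $j\,d(D)(\sqrt a-1)d(D)$. All the errors have order zero. Splitting their coefficients according to Lemma~\ref{l:exp}, we obtain
\begin{equation}\label{wflat}
(\partial_t-\Lambda-\A)w^\flat=B(U,w^\flat)+O_{L^2}(\e^2T^{-1}\|w^\flat\|_{L^2}),
\end{equation}
with $B$ regular of order zero. As in \eqref{zeq}, the variable coefficient terms in the equation for $w_+$ are derivatives, so
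\begin{equation}\label{Yeq}
\|(\partial_t-i\tau_+)\partial_x^{-1}w_+\|_{L^2}\lesssim\e T^{-1/2}\|w\|_{H^{1/4}} .
\end{equation}
In particular, \eqref{lin} is well-posed in the norm $\|\cdot\|_T$, in both time directions.

\emph{Step 2: the normal form.} The factor $\sqrt a$ in $h$ changes the quadratic terms by an expression in the range of $\dd$, so it does not affect residues. Hence the output residues of $B$ vanish, and so do the residues where $U_+$ has frequency zero. What remains are the residues where $w_+$ or $\bar w_+$ has frequency zero. For a plus output these vanish at $k=0$, because of the derivative on the output.

By \eqref{resC} and Lemma~\ref{l:div} we can therefore write
\[
B(U,\jb D^{1/4}w)=C_{m}(U,w_+)+C_{m'}(U,\bar w_+)+\dd B^\sharp(U,\jb D^{1/4}w)
\]
for some multipliers $m,m'$. With $Y=\partial_x^{-1}w_+$, define
\[
w^\natural=w^\flat-\P[Y\zeta_m]-\P[\bar Y\zeta_{m'}]-B^\sharp(U,w^\flat).
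\]
Up to smoothing terms, $B^\sharp(U,\cdot)$ is a pseudodifferential operator of order zero whose off-diagonal entries have order $-\frac12$. The operator $\A$ is scalar at order one and diagonal at order $\frac12$. So their commutator is bounded in $L^2$, with norm $O(\e^2/T)$. Together with \eqref{wflat} and Lemma~\ref{l:Y}, this yields
\begin{equation}\label{wnat}
\|w^\natural-\jb D^{1/4}w\|_{L^2}+T\|(\partial_t-\Lambda-\A)w^\natural\|_{L^2}\lesssim\e\|w\|_T .
\end{equation}
Since $\Lambda+\A$ is skew-adjoint, \eqref{Yeq} and \eqref{wnat} give
\begin{equation}\label{Tnorm}
\|w(t')\|_T\le(1+C\e)\|w(t)\|_T,\qquad t,t'\in I_T .
\end{equation}

\emph{Step 3: duality and interpolation.} On the Fourier side, $\|\cdot\|_T$ is an $L^2$ norm with some weights $\varpi_j(k)$ multiplying $\hat w_j$. Its dual with respect to $\omega$ has the weights $|\omega_j|/\varpi_j$. The flow preserves $\omega$, and \eqref{Tnorm} also applies to its inverse. Hence \eqref{Tnorm} holds in the dual norm. The geometric mean of the two weights is $|\omega_j|^{1/2}$, so interpolation gives
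\[
\|w(t')\|_\omega\le(1+C\e)\|w(t)\|_\omega .
\]

To estimate $w_-$ we repeat Step 2 with $Y=\partial_x^{-1}S_{>1/T}w_+$. We have
\begin{equation}\label{Ytrunc}
T^{-1/2}\|Y\|_{L^2}+T^{1/2}\|w_+-Y_x\|_{L^2}\lesssim\|w\|_\omega ,
\end{equation}
so \eqref{wnat} now holds with $\|w\|_\cH$ on the right. Since $\Lambda+\A$ is diagonal, $\|w_-\|_{H^{1/4}}$ changes by $O(\e\sup\|w\|_\cH)$ on $I_T$.
\end{proof}

\section{The vector field estimates}\label{s:Z}

\subsection{The equation for the vector field derivative}
With $Z=(t+x)\partial_t+2x\partial_x$, define
\[
s=2x\eta-(t+x)\fm,\qquad r+ir^*=\big[(t+x+iy)f_t+2(x+iy)f'+f\big]_{y=\eta}.
\]
Then $\sigma=s_x=Z\eta+2\eta-\fm$. We denote $w^Z=\mathbf D(\sigma,r)$.

\begin{lemma}\label{l:source}
We have $D_ts+r^*=G_1$ and $D_tr-r^*+a\sigma=G_2$, where
\begin{align*}
G_1&=-\tfrac12\eta^2+V(2\eta-\fm)+\eta(\varphi_t+2\varphi_x),\\
G_2&=-\tfrac12\eta^2-\eta\varphi_x+2|\nabla\varphi|^2+\varphi_x\varphi_t-D_t(\eta\vartheta_t)+(a-1)(4\eta-\fm).
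\end{align*}
\end{lemma}

\begin{proof}
Here $\varphi$ and $\vartheta$ are differentiated before taking traces. The first identity follows from
\[
s_t=-Z\fm-\fm,\qquad Z\fm=Z\vartheta+VZ\eta,\qquad r^*=Z\vartheta+\theta+\eta(\varphi_t+2\varphi_x).
\]
For the second let $\tilde Z=Z+2y\partial_y$. Then $r=\tilde Z\varphi+\varphi-\eta\vartheta_t$ and $r^*=\tilde Z\vartheta+\theta+\eta\varphi_t$. Since $\mathcal B$ vanishes on the surface, $a\sigma=-\tilde Z\mathcal B+a(4\eta-\fm)$. Commuting $\tilde Z$ with the derivatives gives
\[
D_t\tilde Z\varphi-\tilde Z\vartheta-\tilde Z\mathcal B=(1+V)\varphi_t+2|\nabla\varphi|^2-2\eta .
\]
It remains to use $D_t\varphi=\varphi_t+\eta\varphi_x+|\nabla\varphi|^2$ and $2\varphi_t=2\theta-2\eta-2\eta\varphi_x-|\nabla\varphi|^2$.
\end{proof}

If $w=\mathbf D(\tilde\sigma,\tilde r)$ is a smooth solution to \eqref{lin} with finite norm $\|w\|_T$, it follows that
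\begin{equation}\label{pair}
\frac d{dt}\omega(w^Z,w)=-\int(G_1+G_2)\tilde\sigma+G_1\tilde r_x\,dx .
\end{equation}
A priori $s$, $r$ and their derivatives are only in $\jb xL^2$. We use \eqref{pair} in integrated form, between the time $0$ and a time at which $\hat w$ is smooth and compactly supported away from zero. It is justified by multiplying $(\tilde s,\tilde r)$ by a cutoff $\chi(x/R)$. The commutators of this cutoff with $V\partial_x$ and $\partial_x\Theta$ tend to zero strongly as $R\to\infty$, as maps from $L^2$ to $\jb x^{-1}L^2$.

At $t=0$, by \eqref{data}, $s$ and $r$ are constants plus $O_{H^2}(\e)$. Hence
\[
\G(t)=1+\e^{-1}\sup_{t'\le t}\ \sup_{\|w\|_\cH\le1}|\omega(w^Z(t'),w)|
\]
is finite for each $t$, and $\G(0)\lesssim1$. By duality,
\begin{equation}\label{wZ}
\|k^{-1/2}\jb k^{3/4}w^Z_+\|_{L^2}+\|k\jb k^{-3/4}w^Z_-\|_{L^2}+\|\sigma\|_{H^{-1/4}}\lesssim\e\G .
\end{equation}
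The first two norms are taken over $k>0$. The function $\sigma$ has no polynomial part because $s\in\jb xL^2$. The main result of this section is the following.

\begin{proposition}\label{p:Z}
We have $\G(t)\la1$.
\end{proposition}

\subsection{Bounds for $LU$}

\begin{lemma}\label{l:L}
Let $t\ge2$.

a) We have $LU_+=F_++\cN_+$ and $LU_-=F_-+\partial_x\cN_-$, where
\[
\|\jb{x/t}^{-1}F_+\|_{L^\infty\cap\dot H^{1/2}}+\|\jb{x/t}^{-1}F_-\|_{L^2}\la\e\G ,
\]
and $\cN_\pm$ are sums of terms $m\P S_{[1/t,t^\delta]}((t+x)n_l)$. More precisely, with $\cN$ of the same type,
\[
\cN_+=2i\P S_{[1/t,t^\delta]}\big((t+x)(n_1-n_2)\big)+\partial_x\cN .
\]

b) We have $U=U'+U''$, with holomorphic summands satisfying
\[
\|U'\|_{L^\infty}\la\e t^{-1/2},\qquad t^{-1}\|LU'\|_{L^2}+\|U''\|_{L^2}\la\e\,\G^{2/3}t^{-1/2}.
\]
\end{lemma}

\begin{proof}
a) The linear part of $(\sigma,r)$ is $((Z+2)\eta+H\psi,(Z+1)\psi)$, with the time derivatives given by the linear flow. Using $x=-i\partial_k$ and $\tau-2k=-\tau(2\tau+1)$, we find that its diagonal components are
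\[
-i\tau_j(2\tau_j+1)Lu_j+(\tau_j'-1)u_j .
\]
The nonlinear part is $(-\partial_x[(t+x)n_1],\,(t+x)n_2+r_1)$, where
\[
r_1=-\varphi_y(\sigma-2\eta+\fm)+\eta(2\varphi_y-\vartheta_t),\qquad \|r_1\|_{H^{-1/4}}\la\e\G .
\]
We solve for $LU_j$ at frequencies $1/t\lesssim k\lesssim t^\delta$, and use \eqref{wZ} and the bound for $\|u\|_{L^2}$. On the plus branch every term except $w^Z_+$ contains a factor $k$, and we divide by it. The $L^\infty$ bound follows from the $\dot H^{1/2}$ bound with a logarithmic loss. The frequencies $k\lesssim1/t$, and the commutator of $x$ with the cutoff, are included in $F_\pm$ by \eqref{low}. On the minus branch we use $\|S_{<1/t}U_-\|_{L^2}\la\e/t$ instead.

b) Let $k_0=\G^{2/3}/t$. If $k_0\ge1$ take $U'=0$. Otherwise, by \eqref{low}, the frequencies below $k_0$ can be placed in $U''$. For $U^0=S_{[k_0,t^\delta]}U$, the computation in (a) gives
\[
\|\jb{x/t}^{-1}LU^0\|_{L^2}\la\e(\G k_0^{-1/2}+t^{1/2})\lesssim\e\,\G^{2/3}t^{1/2}.
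\]
Let $\chi$ be a bump function equal to $1$ on $[-2,2]$. Since $|\tau_j'|\le1$, this bound implies $\|(1-\chi(x/t))U^0\|_{L^2}\la\e\G^{2/3}t^{-1/2}$. We take $U'=\P S_{>k_0/8}(\chi(x/t)U^0)$. The commutator of $x$ with $\P S_{>k_0/8}$ has norm $O(t)$ and annihilates $U^0$, so it contributes an acceptable term.
\end{proof}

The exponent $\frac23<1$ is what allows us to lose powers of $t^\delta$ in the next proof.

\subsection{Proof of Proposition~\ref{p:Z}}
Let $w$ solve \eqref{lin}, with $\|w\|_\cH\lesssim1$ on $I_T$. We will show that the integral of \eqref{pair} over any subinterval of $I_T\cap[0,t]$ is $O^*(\e^2\G(t)^{2/3})$. Summing over $T$ with the help of Proposition~\ref{p:lin} then gives $\G\la\G^{2/3}$, which suffices. We may assume that $T$ is large.

Each term in $G_1$ and $G_2$ contains at most one factor whose linear part involves $u_-$ rather than $U_-$. We estimate that factor in $L^2$. The terms of order three and higher are then $O^*(\e^3/T)$ in $L^2$, which is acceptable. The quadratic terms contribute $\Re\jb{Q(U,u),w}$, where $Q$ is regular and has two further properties:
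\begin{itemize}
\item[(Q1)] Its minus component is a derivative. This is because $w_-$ enters $\tilde\sigma$ and $\tilde r_x$ with a factor $k$.
\item[(Q2)] Its symbols for three plus waves vanish at the origin. Indeed, at a constant elevation $\eta$ we have $\varphi_t=0$ and $\theta=\eta$ to first order, so $G_1+G_2$ vanishes to second order.
\end{itemize}
Let $Y=\partial_x^{-1}S_{>1/T}w_+$. By \eqref{Ytrunc} we may replace $w_+$ by $Y_x$ in any such trilinear form. We first list four kinds of acceptable terms.

\smallskip
\emph{1. Terms $\dd B(U,u)$ with $B$ regular.} We integrate by parts in time, as in \cite{Sh}, using $\|(\partial_t-\Lambda)w\|_{H^{-1}}\lesssim\e T^{-1/2}$. The resulting quartic terms are $O^*(\e^3/T)$.

\smallskip
\emph{2. Regular terms in $(U,U)$ whose symbol is divisible by the difference $\Delta$ of the group velocities of the inputs.} These have no space resonances in the sense of \cite{GMS}. If $B_b$ has symbol $b$, then
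\begin{equation}\label{space}
tB_{\Delta b}(g,h)=B_b(g,Lh)-B_b(Lg,h)+B_{\tilde b}(g,h),
\end{equation}
where $\tilde b$ is a multiple of $(\partial_1-\partial_2)b$. We apply this to $U'$ and estimate the terms containing $U''$ directly. By Lemma~\ref{l:L}(b), $\|B_{\Delta b}(U,U)\|_{L^2}\la\e^2\G^{2/3}/T$.

\smallskip
\emph{3. Terms $m\,\partial_x(U_+^2)$ with a plus output.} We move a second derivative from $Y_x$ to the product, and write
\[
m(k_3)k_3^2=m(k_3)(k_1-k_2)^2+4m(k_3)k_1k_2=\Delta b_1+\Phi b_2 ,
\]
with $b_1,b_2$ regular and $b_1(0,0)=0$. For the part $\Phi b_2$, paired with $Y$, we integrate by parts in time and use \eqref{Yeq}. For the part $\Delta b_1$ we use \eqref{space} as above.

The boundary terms, the term from \eqref{Yeq} and the term with $\tilde b_1$ are bounded directly, using $\|Y\|_{L^2}\lesssim T^{1/2}$. In all the other terms the inputs are holomorphic and one of them is differentiated; recall here that $(\partial_t-\Lambda)U$ is a derivative. For these, \eqref{com} gives
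\[
|\jb{g_xh,Y}|+|\jb{gh_x,Y}|\lesssim\|g\|_{L^2}\|h\|_{L^\infty}\|Y_x\|_{L^2},
\]
so they are again $O^*(\e^2\G^{2/3}/T)$.

\smallskip
\emph{4. The forms $\Re\jb{C_m(U,Y^\sharp_x),u}$.} By Lemmas~\ref{l:zeta} and~\ref{l:Y} and the skew-adjointness of $\Lambda+\A$,
\[
\frac d{dt}\jb{\P[Y^\sharp\zeta_m],\zeta^0}=\jb{C_m(U,Y^\sharp_x),u}+O^*(\e^2/T),
\]
and the pairing on the left is $O^*(\e^2)$.

\smallskip
Now we decompose $Q$. By \eqref{resC} and (Q2), terms of the fourth kind remove all output residues, and they create no other residues. The input residues are of three types.

For one plus input, one minus input and a minus output, (Q1) shows that the residue is a multiplier applied to $U_-$. Here $\Delta\neq0$, so a term of the second kind removes it. For inputs $U_+,\bar U_+$ and a plus output, the residue vanishes at $k=0$ by (Q2). So it is divisible by $1-\tau_+'$, and a term of the second kind removes it. That term has no output residue, since $\Delta=0$ on that edge. For inputs $U_+,U_+$ and a plus output, (Q2) shows that a term of the third kind removes the residue. What is left is of the first kind, by Lemma~\ref{l:div}. \qed

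\section{The bounds along rays}\label{s:rays}

In this section $t$ is large. By Proposition~\ref{p:Z} and Lemma~\ref{l:L},
\begin{equation}\label{LU}
|LU|\la\e\jb{x/t}.
\end{equation}
For $v=x/t$ and $j=\pm1$ we set
\[
\lambda_j=\min\{|v-j|,1\},\qquad \rho_j=\lambda_jt^{1/2}.
\]
If $0<jv\le1$, the equation $\tau_j'(k)=v$ has the solution $k_v=(1-v^2)/4v^2$. The associated phase is $\phi=(t-x)^2/4x$, with $\phi_x=-k_v$. In this region we define the amplitude
\[
\gamma=t^{1/2}e^{-i\phi}U_j .
\]

\subsection{The solution at a fixed time}

\begin{lemma}\label{l:point}
Let $m$ be a multiplier.
\begin{enumerate}
\item[(a)] If $\frac12t^{-\delta}\le jv\le1$, then $mU_j=m(k_v)U_j+O^*(\e/t)$. In particular $|\gamma_x|\la\e t^{-1/2}$.
\item[(b)] If $\rho_j\ge1$, and either $jv>1$ or $jv\le2t^{-\delta}$, then $|mU_j|\la\e/(\lambda_jt)$.
\item[(c)] For all $x$ we have $|\partial_xmU_+|\la\e t^{-1}(1+\rho_+)$.
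\item[(d)] If $|v+1|\le2t^{-3/10}$, then $|mU_-|\la\e t^{-1/2-3/100}$.
\item[(e)] If $t^{-\delta}\le jv<1$, $\rho_j\ge t^\beta$ and $|x-x'|\ll\lambda_j|x|$, then
\[
|\gamma(x)-\gamma(x')|\la\e\Big(\frac{|x-x'|}{\lambda_jt}\Big)^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
At the point $x=vt$, every smooth symbol $b$ satisfies
\begin{equation}\label{divide}
t\,b(k)(v-\tau_j'(k))U_j=b(k)LU_j-ib'(k)U_j .
\end{equation}
We use this with $k\le t^\delta$, together with \eqref{LU}. For (a) take $b=(m(k)-m(k_v))/(v-\tau_j')$. For (b) take $b=m/(v-\tau_j')$. The kernels of $b$ and $b'$ then have $L^1$ norms $O^*(\lambda_j^{-1})$ and $O^*(\lambda_j^{-2})$. For (c), write $k$ as a multiple of $1-\tau_+'=(v-\tau_+')+(1-v)$.

For (d) let $k_0=t^{-28/100}$. The frequencies above $k_0$ contribute $O^*(\e/(k_0t))$, as in (b). Let $g=\chi(x/t)S_{<k_0}mU_-$. Then $\|g\|_{L^2}\la\e k_0$ by Lemma~\ref{l:zeta}(b), and $\|Lg\|_{L^2}\la\e k_0t^{1/2}$ by Lemma~\ref{l:L}(a). We conclude with the linear dispersive estimate $\|g\|_{L^\infty}^2\lesssim t^{-1}\|g\|_{L^2}\|Lg\|_{L^2}$.

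For (e) we drop the index $j$ from $\lambda$ and $\rho$. Let $\Pi$ be a smooth cutoff to $|k-k_v|\le k_v/10$, equal to $1$ on half of this interval. Consider a window around $x$ of length $\lambda|x|/1000$. There, arguing as in (b), the functions $(1-\Pi)U_j$ and $U_{-j}$ are $O^*(\e/(\lambda t))$.

A product of two factors $\Pi U_j$ or $\overline{\Pi U_j}$ is annihilated by $\Pi$. Thus $\Pi\cN_j=O^*(\e/\rho)$ in the window, and the same bound holds for $[x,\Pi]U_j$. By Lemma~\ref{l:L}(a),
\[
L\Pi U_j=O^*_{L^2}(\e\lambda^{-1/2})+O^*_{L^\infty}(\e/\rho)
\]
in the window. As in (a), $t\partial_x(e^{-i\phi}\Pi U_j)$ obeys the same bounds. Integrating over a length $\ell=|x-x'|$ we obtain
\[
|\gamma(x)-\gamma(x')|\la\e\big((\ell/\lambda t)^{1/2}+\rho^{-1}\big).
\]
This proves (e) if $\ell\ge1/\lambda$. For smaller $\ell$ it follows from (a).
\end{proof}

\subsection{The conservation of momentum}
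Let
\[
\fp=\eta\psi_x+\tfrac12\eta^2,\qquad \fj=\tfrac12\eta^2+\tfrac13\eta^3+\eta^2\psi_x+\tfrac12\eta\Re\fg .
\]
A direct computation with \eqref{ww} gives
\begin{equation}\label{mom}
\fp_t+\fj_x=-\tfrac12\Im\fg .
\end{equation}
The quadratic part of $t\fj-x\fp$ is $-\eta\,\Im\sum L(\tau_j+\frac12)U_j$. Hence
\begin{equation}\label{flux}
|t\fj-x\fp|\la\e^2t^{-1/2}\jb{x/t}.
\end{equation}
The right side of \eqref{mom} has small averages, because $\fg\,dx$ is the trace of a holomorphic differential. Let $\chi_0(x)=(1+x^2)^{-2}$.

\begin{lemma}\label{l:cauchy}
Let $\chi$ be one of the functions $\chi_0$, $\chi_0'$, $x\chi_0'$, and let $\ell\ge t^{1/2}$. Then
\[
\Big|\int\chi\Big(\frac{x-x_0}{\ell}\Big)\fg\,dx\Big|\la\e^2\Big(t^{-3/2}+\frac1{t\ell}+\frac1{\ell^2}\Big).
\]
If in addition $|x_0|\lesssim t$ and $|x_0+t|\ge t^{7/10}$, then $\ell^{-2}$ can be replaced by $|x_0+t|^{-2}$.
\end{lemma}

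\begin{proof}
Replacing $x$ by $x+i\eta$ in $\chi$ costs $O(\e^3t^{-3/2})$. Since $\fg\,dx=(f')^2d(x+i\eta)$, the new integral is a residue at $x_0-i\ell$. It is bounded by $\ell\sup|f'|^2$, with the supremum taken over the disc of radius $\ell/2$ around that point. In this disc, Cauchy's formula and the relation $\psi+i\theta=u_++u_-+i(\theta+H\psi)$ give
\[
f'(x+iy)=\partial_xe^{yk}(u_++u_-)(x)+O^*\big(\e/(t\ell)\big).
\]
The plus term is $O(\e t^{-1/2}/\ell)$. The minus term is $O^*(\e\ell^{-3/2})$, by the $L^2$ bound for $u$. This proves the first claim.

For the second we may assume $\ell\le|x_0+t|\approx\lambda_-t$. The frequencies $k\gtrsim\lambda_-$ are negligible, since $\ell\lambda_-\gtrsim t^{1/5}$. For $k\ll\lambda_-$ we use \eqref{divide}, with $b$ a cutoff of $\tau_-e^{yk}/(v-\tau_-')$. Both $b$ and $kb'$ have $L^2$ norm $O(\ell^{-1/2}\lambda_-^{-1})$, and the kernel of $kb$ has $L^1$ norm $O(\ell^{-1}\lambda_-^{-1})$. By Lemma~\ref{l:L}(a), the minus term is $O^*(\e\ell^{-1/2}/(\lambda_-t))$.
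\end{proof}

\begin{proposition}\label{p:ray}
Let $m$ be a multiplier and $\Gamma(t,v)=t|mU_j(t,vt)|^2$. If $\rho_+=\rho_+(t,v)\ge t^\beta$, then
\[
|\Gamma(t',v)-\Gamma(t,v)|\lesssim\e^2\rho_+^{-1/50},\qquad t\le t'\le T_{max}.
\]
\end{proposition}

\begin{proof}
By dyadic summation we may assume $t'\le2t$. Suppose that $jv<t^{-\delta}$, or $jv>1$, or $j=-1$ and $|v+1|<t^{-3/10}$. Then both terms are small enough by Lemma~\ref{l:point}(b),(d).

In the remaining case let $\lambda=\lambda_j$, $\rho=\rho_j$ and $h=\lambda\rho^{-1/4}$, all frozen at time $t$. Note that $\rho\ge t^{1/5}$ if $j=-1$. Consider
\[
\mathcal P(t')=\frac1h\int\chi_0\Big(\frac{x/t'-v}{h}\Big)\fp(t',x)\,dx .
\]
We apply \eqref{mom}, \eqref{flux}, and Lemma~\ref{l:cauchy} with $\ell=ht'\approx t^{1/2}\rho^{3/4}$. This gives
\[
t\,\Big|\frac{d\mathcal P}{dt'}\Big|\la\frac{\e^2}{h}\Big(t^{-1/2}+\frac1{\lambda_-^2t}\Big)\lesssim\e^2\rho^{-1/4}.
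\]

Next we evaluate $\mathcal P$. The region $|x/t'-v|>h\rho^{1/8}$ contributes $O(\e^2\rho^{-3/8})$. In the complementary region, Lemma~\ref{l:point} and the relation $\tau_j(k_v)+\frac12=\frac1{2v}$ give
\[
t'\fp=\frac1{2v}\big(\Im(\gamma_0e^{i\phi})\big)^2+O^*(\e^2\rho^{-1/16}),\qquad \gamma_0=\gamma(t',vt').
\]
The oscillating part of the square is negligible after an integration by parts, since $k_v\ell\gtrsim\rho^{7/4}$. Therefore
\[
\mathcal P=\frac{\pi}{8v}|\gamma_0|^2+O^*(\e^2\rho^{-1/16}).
\]
So $|\gamma_0|^2$ changes by $O^*(\e^2\rho^{-1/16})$, and by Lemma~\ref{l:point}(a) so does $\Gamma$. Finally $\rho\ge\rho_+^{2/5}$, and the factor $t^{C\delta}$ is absorbed because $\delta\ll\beta$.
\end{proof}

\section{The front}\label{s:front}

Near the front, the bounds obtained so far lose a factor $t^{C\delta}$. We recover this loss by identifying the solution. We first note that
\begin{equation}\label{E}
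E'=\tfrac i2(XE-1),\qquad E(0)=\tfrac{\sqrt\pi}2e^{i\pi/4},\qquad
E=\sqrt\pi\,e^{i(X^2+\pi)/4}1_{X<0}+\frac1X+O(|X|^{-3})
\end{equation}
as $|X|\to\infty$. Consequently $\cE=\log|X|+c_\pm+O(|X|^{-1})$ as $X\to\pm\infty$.

\begin{proposition}\label{p:front}
Let $\e^{-1/4}\le T\le T_{max}$, and set $z_T(X)=T^{1/2}z(T,T+T^{1/2}X)$ and $q=z_T(0)/E(0)$. Then for $|X|\le T^{2\beta}$ we have
\[
z_T\,(1+\tfrac i2q\cE)=qE+O(\e T^{-2\beta}),\qquad \Re q=\tfrac\pi8|q|^2+O(\e T^{-2\beta}).
\]
\end{proposition}

The rest of this section contains the proof.

\subsection{The Benjamin--Ono approximation}
With $J$ as in \eqref{zeq}, define
\[
n=2\Re z,\qquad p=J-\tfrac12z^2,\qquad F=\frac{Lz}{1+i(x-t)/t}-tz^2-tp .
\]
The functions $z,p,F$ are holomorphic. The denominator serves only to make $F$ bounded. We now rescale: the old time is $Tt$, the old $x-t$ is $T^{1/2}X$, and $z,p$ are multiplied by $T^{1/2}$ and $T$ respectively. A prime denotes $\partial_X$, and $\la$ allows factors $T^{C\delta}$. We use the parameters
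\[
R=T^{300\beta},\qquad t_0=R^{-64},\qquad t_0\le t\le1 .
\]
By \eqref{LU} and Lemma~\ref{l:point}, on the whole line we have
\begin{equation}\label{glob}
t^{1/2}|z|+t|p|+|F|+t^{3/2}|(|z|^2)'|\la\e,\qquad |z'|\la\e R^C\jb X .
\end{equation}
Moreover, for $R^{-2}\lesssim|X|\lesssim R$ and $|X-\tilde X|\le|X|/2$,
\begin{equation}\label{holder}
t\,\big||z(X)|^2-|z(\tilde X)|^2\big|\la\e\,\big(|X-\tilde X|/|X|\big)^{1/2}.
\end{equation}
For $X<0$ this comes from parts (a) and (e) of that lemma, and for $X>0$ from part (b). In both cases we use the Lipschitz bound in \eqref{glob} for the shortest distances.

We call $g$ \emph{small in} $H^l$ if $\|\jb X^{-C}g\|_{H^l}\lesssim\e R^CT^{-c_1}$, where $C$ and $c_1>0$ do not depend on $\beta$. We write $g\simeq h$ if $g-h$ is small. Since $\beta$ is small, such errors beat any fixed power of $R$. Let $\chi$ be a bump function on the scale $R$, equal to $1$ on $[-R,R]$.

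\begin{lemma}\label{l:BO}
We have
\begin{align}
z_t&\simeq iz''-zz'-p' &&\text{in }H^{-1},\label{bo1}\\
2\Re p&\simeq|z|^2&&\text{in }L^2,\label{bo2}\\
F&\simeq Xz+2itz'-tz^2-tp&&\text{in }L^2,\label{bo3}\\
2\Re F&\simeq Y_1+t|z|^2&&\text{in }L^2,\label{bo4}
\end{align}
where $\|\tilde\chi Y_1\|_{L^\infty\cap\dot H^{1/2}}\la\e$ for every bump function $\tilde\chi$ on the scale $R$.
\end{lemma}

\begin{proof}
In this proof, bounded means $O(\e R^C)$ with a polynomial weight. By Lemma~\ref{l:point}(b),(c), the rescaled $mU_\pm$ have bounded derivatives, while $mU_-$, $\psi_x$, $\theta_x$ and $\eta-n$ are small in $L^\infty$. Hence the quadratic expressions $n_l$, $J$, $\cN_+$ and $\cN$ are bounded in $H^1$. The distant contributions to the projections are harmless, by the uniform bounds on $n_l$.

By Lemma~\ref{l:L}(a), $Lz$ is then bounded in $H^{1/2}$. In the old variables $Lz=(x-t)z+t(1-\tau_+')z$, so $z$ is bounded in $H^{3/2}$.

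Now each extra factor $k$ in the old variables becomes $iT^{-1/2}\partial_X$. Since the frequencies are at most $T^{1/2+\delta}$, such a factor gains $T^{-1/4+C\delta}$ at the cost of half a derivative. Thus \eqref{bo1} and \eqref{bo3} follow from $\tau_+=k-k^2+O(k^3)$. By \eqref{zeq},
\begin{equation}\label{ReJ}
2\Re J=n_1-n_2+\partial_x(\dots)=\fp+\tfrac12\Re\fg+\partial_x(\dots)
\end{equation}
in the old variables, where the dots stand for real parts of multipliers applied to $\P n_l$. So $2\Re J\simeq\frac12n^2$, which is \eqref{bo2}. Finally, $2\Re F-t|z|^2\simeq2\Re Lz-tn^2$. By Lemma~\ref{l:L}(a), this gives \eqref{bo4} with $Y_1=\Im F_+-S_{<1/t}((t+x)(n_1-n_2))$, in the old variables.
\end{proof}

We introduce the real function
\[
\ff=Y_0+t|z|^2,\qquad Y_0=Xn+2tHn'-tn^2 ,
\]
so that $\ff\simeq2\Re F$ in $L^2$. For the exact Benjamin--Ono flow, $\ff$ is the nonlinear vector field of \cite{ITbo}, and its $L^2$ norm is conserved; see also \cite{Ger} for the underlying Lax pair identity. Here we only know that $\ff$ is roughly of size $\e$ for $|X|\le R$. We will show that it is much smaller, first at time $t_0$ and then at time $1$.

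\subsection{The mean flow}

\begin{lemma}\label{l:mean}
We have $\|\chi\ff(t_0)\|_{L^2}\la\e R^{-1}$.
\end{lemma}

\begin{proof}
Let $\varpi$ be the multiple of $\chi_0((X-X_0)/\ell)$ with integral one, where $\ell=R^{-8}$ and $|X_0|\lesssim R$. By \eqref{bo4} and \eqref{holder}, $2\Re F$ differs from its average against $\varpi$ by $O^*(\e R^{-1})$ in $L^2(|X_0|\lesssim R)$. It remains to estimate the averages. For this we may replace $2\Re F$ by
\begin{equation}\label{f2}
2\Re Lz-t\fp-t\Re z^2 ,
\end{equation}
since the difference is small in $L^2$, and is $O^*(\e\jb{x/t})$ everywhere.

We return to the old variables, with $X=x-t$. The final time is $t_1=Tt_0$, and $\varpi$ has width $D=T^{1/2}\ell=R^{24}t_1^{1/2}$. Its center satisfies $|X_0|\lesssim R^9D$.

The last term in \eqref{f2} is computed by residues. Extend the identity $Xz=Lz-t(1-\tau_+')z$ holomorphically to the lower half plane. At depth comparable to $D$ it gives $|z|\la\e/D$. So the average of $tz^2$ is $O^*(\e t_1/D^2)$. By the same identity, we may replace $2\Re Lz$ by $Xn$, with an error $O^*(\e t_1^{1/2}/D)$.

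By \eqref{zeq} and \eqref{ReJ},
\[
n_t+\partial_x\big(n+\fp+\tfrac12\Re\fg+\partial_xg\big)=0,\qquad |g|\la\e\jb t^{-1/2}.
\]
Combining this with \eqref{mom} we obtain the virial identity
\[
\frac d{dt}\int\varpi\,(Xn-t\fp)\,dx=\int-\varpi'\,(t\fj-x\fp)+\frac t2\varpi\,\Im\fg+\frac12(X\varpi)'\,\Re\fg-(X\varpi)''g\,dx .
\]
At $t=0$ the Fourier transform of $n$ is continuous at zero, with value $M$. Hence $\|xn(0)\|_{L^2}\lesssim\e$, and the initial value of the integral is $O(\e D^{-1/2})$. For $t\le T^{1/4}$, the $L^2$ bounds and the bound for $g$ show that the right side is $O^*(\e R^CT^{1/8}/D)$. For later times we use \eqref{flux} and Lemma~\ref{l:cauchy}, the latter in its second form once $t\gg R^9D$. Integrating up to $t_1$ gives
\[
\Big|\int\varpi\,(Xn-t_1\fp)\,dx\Big|\la\e\big(R^9t_1^{1/2}/D+R^CT^{-1/8}\big)\lesssim\e R^{-15},
\]
which is more than enough.
\end{proof}

\subsection{The localized conservation law}
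We go back to the rescaled variables, and set
\[
\tA_0=-z\partial_X-\partial_X\circ\bar z,\qquad \A_0=\P\tA_0 .
\]

\begin{lemma}\label{l:feq}
We have $\ff_t\simeq2\Re(iF''+\A_0F)$ in $H^{-3}$.
\end{lemma}

\begin{proof}
Multiplication by $z$ preserves smallness in $L^2$ and in $H^{-1}$. Lemma~\ref{l:BO} gives
\[
n_t\simeq Hn''-nn',\qquad (F-tp)'\simeq2tz_t+(Xz)' .
\]
From these two relations we compute
\begin{equation}\label{two}
\begin{aligned}
\partial_tY_0&\simeq2\Re\big(i(F-tp)''\big)-2n\Re(F-tp)',\\
\partial_t(t|z|^2)&\simeq\Re\big(\bar z(F-tp)'\big)-\tfrac12X(|z|^2)' .
\end{aligned}
\end{equation}
Next we multiply \eqref{bo3} by $\bar z$ and by $\bar z'$, and use \eqref{bo2}. This gives
\begin{align}
t(|z|^2)'&\simeq\Im(\bar zF)+t\Im(zp),\label{mod}\\
\tfrac12X(|z|^2)'&\simeq\Re(\bar z'F)-t\Re(z'p)+\tfrac12tn(|z|^2)' .\label{mod2}
\end{align}
The function $2t\Re p'-\Im(\bar zF)-t\Im(zp)$ is small in $H^{-1}$, and by \eqref{glob} it is bounded in $W^{-1,\infty}$ without weights. The kernel of $H\partial_X$ decays like $X^{-2}$, so applying $H\partial_X$ to it gives a small function. Since $p$ and $zp$ are holomorphic, this means that
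\[
2t\Re(ip'')\simeq H\partial_X\Im(\bar zF)+t\Re(zp)' .
\]
We insert this and \eqref{mod2} in the sum of the two relations \eqref{two}. The terms without $F$ add up to $\frac12tn(|z|^2-2\Re p)'\simeq0$. The other terms are
\[
2\Re(iF'')-2\Re(zF')-\partial_X\big(\Re(\bar zF)+H\Im(\bar zF)\big)=2\Re(iF''+\A_0F).\qedhere
\]
\end{proof}

\begin{lemma}\label{l:fsmall}
At $t=1$ we have $\|\chi\Re F\|_{L^2}\la\e R^{-1/4}$.
\end{lemma}

\begin{proof}
Let $h=\P(\chi\ff)$. Except under the time derivative, we may replace $\ff$ by $2\Re F$. We claim that, up to small errors,
\begin{equation}\label{heq}
h_t=ih''+\A_0h-2i\partial_X\P(\chi'\ff)+O^*_{L^2}(\e R^{-1/2}t^{-1/2}).
\end{equation}
This follows from Lemma~\ref{l:feq} and \eqref{com}, because $\|\chi'\|_{L^2}\lesssim R^{-1/2}$. For the linear term the claim is immediate. For the nonlinear term, first observe that
\[
\bP(\chi\A_0F)=-\bP\big(z\bP(\chi F')\big)-\bP\big(\chi\partial_X\P(\bar zF)\big)
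\]
is acceptable. Next,
\[
\P(\chi\A_0F)=\P\tA_0(\chi F)+\P(n\chi'F)+\P\big(\chi\partial_X\bP(\bar zF)\big),
\]
and the last two terms are acceptable. Finally, $g=h-\chi F=[\P,\chi]2\Re F$ satisfies $\|g'\|_{L^2}\la\e R^{-1/2}$, and $\|\P\tA_0g\|_{L^2}\lesssim\|z\|_{L^\infty}\|g'\|_{L^2}$.

By \eqref{bo4}, \eqref{glob} and \eqref{holder} we have, up to small errors in $L^2$,
\begin{equation}\label{half}
\|\chi\ff\|_{\dot H^{1/2}}\la\e R^{1/2}t^{-1/4},\qquad \|\chi'\ff\|_{\dot H^{1/2}}\la\e R^{-1}.
\end{equation}
Let $S=S_{<\Xi}$, where $\Xi$ is a large fixed power of $R$, and pair \eqref{heq} with $S^2h$. The small errors remain negligible. By \eqref{half}, the term containing $\chi'$ contributes $O^*(\e^2R^{-1/2}t^{-1/4})$. For the term containing $\A_0$ we have
\[
\Re\jb{\A_0h,S^2h}=-\Re\jb{[S^2,z]h',h}.
\]
Since $z$ and $h$ are holomorphic, $[S^2,z]h'$ has frequency $\gtrsim\Xi$. By Friedrichs' commutator lemma, \eqref{glob} and \eqref{half}, this term is bounded by
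\[
\|\jb X^{-1}z'\|_{L^\infty}\|h\|_{L^2}\|\jb XS_{\gtrsim\Xi}h\|_{L^2}\la\e^2R^C\Xi^{-1/2}\le\e^2R^{-1}.
\]
Altogether,
\[
\frac d{dt}\|Sh\|_{L^2}^2\la\e R^{-1/2}t^{-1/2}\|Sh\|_{L^2}+\e^2R^{-1/2}t^{-1/4}.
\]
We integrate from $t_0$ to $1$ using Lemma~\ref{l:mean}, and bound $(1-S)h$ by \eqref{half}.
\end{proof}

\subsection{Proof of Proposition~\ref{p:front}}
We fix $t=1$, so that $z=z_T$. Write
\[
F=\P(2\chi\Re F)+\P(2(1-\chi)\Re F).
\]
For $|X|\le R/2$ the second term is purely imaginary, with derivative $O^*(\e/R)$. So there is a real constant $c'=O^*(\e)$ such that
\[
\|F-ic'\|_{L^2(|X|\le R^{1/2})}\la\e R^{-1/4}.
\]
Let $\tilde p=p+ic'-\P(\chi(2\Re p-|z|^2))$. The last term is negligible in $L^2$, and $2\Re\tilde p=|z|^2$ holds exactly for $|X|\le R$.

By \eqref{mod}, the holomorphic function $\tilde p'+\frac i2z\tilde p$ has real part $O^*(\e R^{-1/4})$ in $L^2(|X|\le R^{1/2})$. Elsewhere its real part is controlled by \eqref{glob}. Arguing as for $F$, it equals an imaginary constant up to $O^*(\e R^{-1/8})$ in $L^2(|X|\le R^{1/4})$. To estimate the constant we average over $X\approx R^{1/4}$, where $|z|\la\e/X$. This shows that it is $O^*(\e R^{-1/4})$. Together with \eqref{bo3}, we have obtained the local system
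\[
z'=\tfrac i2(Xz-z^2-\tilde p)+e_1,\qquad \tilde p'=-\tfrac i2z\tilde p+e_2,\qquad \|e_l\|_{L^2(|X|\le R^{1/4})}\la\e R^{-1/8}.
\]
In particular $p_0=\tilde p(0)=O^*(\e)$.

This system can be linearized. With $\Omega=\exp(\frac i2\int_0^Xz)$, we have
\[
\Omega'=\tfrac i2z\Omega,\qquad (z\Omega)'=\tfrac i2Xz\Omega-\tfrac i2\tilde p\Omega+e_1\Omega,\qquad (\tilde p\Omega)'=e_2\Omega .
\]
We solve for $(\Omega,z\Omega,\tilde p\Omega)$ on the interval $|X|\le R_1:=R^{1/100}=T^{3\beta}$. When $e_1=e_2=0$ the propagator is $O(R_1^2)$. The errors therefore change the solution by $O^*(R_1^4\|e\|_{L^1})=O^*(\e R_1^{-2})$. By \eqref{E}, for some constant $c''=O^*(\e)$,
\[
z\Omega=p_0E+c''e^{iX^2/4}+O^*(\e R_1^{-2}).
\]
Integrating, we find $|\Omega|\la1$. At $X=R_1$ both $z\Omega$ and $p_0E$ are $O^*(\e/R_1)$, so $c''=O^*(\e/R_1)$. Thus
\[
z\Omega=p_0E+O^*(\e/R_1),\qquad \Omega=1+\tfrac i2p_0\cE+O^*(\e/R_1).
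\]
In particular $q=p_0+O^*(\e/R_1)$. Since $2\Re p_0=|z(0)|^2=\frac\pi4|q|^2$, the proposition follows. \qed

\section{Proofs of the main theorems}\label{s:proofs}

We set $T_*=\e^{-1/4}$ and $\kappa=\beta/2000$. By Lemma~\ref{l:energy} and continuity, Theorem~\ref{t:global} follows once \eqref{boot} is improved to a bound whose constant does not depend on $C_0$.

\medskip
\textbf{Step 1: The initial stage.} For $t\le T_*$, Duhamel's formula and \eqref{HN} give
\[
\|U(t)-e^{t\Lambda}U(0)\|_{W^{K,\infty}}\lesssim\e^2t .
\]
The Fourier transform of $U(0)$, multiplied by $\jb k^{N-1}$, is $O(\e)$ in $H^1(0,\infty)$. By van der Corput's lemma, the improved bound holds up to time $T_*$. Further, $\hat z(0)$ equals $M$ at $k=0$. Stationary phase at this endpoint gives
\begin{equation}\label{init}
q(T_*)=\frac M{2\pi i}+O(\e T_*^{-1/4}+\e^2T_*^{3/2})=\frac M{2\pi i}\big(1+O(\e^{1/20})\big).
\end{equation}

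\medskip
\textbf{Step 2: Matching.} For $T\ge T_*$ let
\[
\nu(T)=\frac1{q(T)},\qquad \mu(T)=\frac{2\pi}{|M|}+\frac14\log T .
\]
We claim that
\begin{equation}\label{nu}
|\nu(T)+i\mu(T)|\lesssim\e^\kappa/|M| .
\end{equation}
At $T=T_*$ this follows from \eqref{init}. This is where we use that $M$ is negative. By continuity, in proving \eqref{nu} we may assume that $|\nu+i\mu|\le1/|M|$.

Since $\e^{1+\kappa}\le|M|\lesssim\e$, we have $1\lesssim\e\mu\lesssim\e^{-\kappa}\log T$. So the quantity
\[
\varsigma(T)=\e^2\mu^2T^{-\beta/50}
\]
is small. For $|X|\le T^{2\beta}$ we have $|\cE|\le2\beta\log T+C$. Therefore $A=\nu+\frac i2\cE(X)$ satisfies $-\Im A\approx|A|\approx\mu$, and Proposition~\ref{p:front} gives
\begin{equation}\label{zA}
z_TA=E+O(\varsigma),\qquad \Re\nu=\tfrac\pi8+O(\mu\varsigma).
\end{equation}

Now follow the ray which passes through $X=-2T^\beta$ at time $T$. At a time $T'\in[T,2T]$ it is located at $X=-2T^\beta(T'/T)^{1/2}$. Along this ray, by \eqref{E},
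\[
|E|^2=\pi+O(T^{-\beta}),\qquad A=\nu(T')+\tfrac i4\log T'+\text{const}+O(T^{-\beta}).
\]
By Proposition~\ref{p:ray}, $|z_{T'}|^2\approx\mu^{-2}$ varies along the ray by $O(\e^2T^{-\beta/50})$. By \eqref{zA}, both $|A|$ and $\Re A$ then vary by $O(\mu\varsigma)$, and hence so does $A$. Thus
\begin{equation}\label{run}
\nu(T')+\tfrac i4\log T'=\nu(T)+\tfrac i4\log T+O(\mu\varsigma).
\end{equation}
The sum of $\mu\varsigma$ over dyadic $T\ge T_*$ is at most
\[
C|M|^{-1}\e^{-2\kappa}T_*^{-\beta/100}=C|M|^{-1}\e^{3\kappa}.
\]
This proves \eqref{nu}.

\medskip
\textbf{Step 3: Closing the bootstrap.} Let $t\ge T_*$, and let $\Gamma$ be as in Proposition~\ref{p:ray}, with $m=\partial_x^l$ and $l\le K$.

Suppose first that $\rho_+\le2t^\beta$. Then \eqref{zA} gives $t^{1/2}|z|\le C/\mu\le C\e$ with an absolute constant. By Lemma~\ref{l:point}(b),(c), the function $U_-$, the difference $U_+-2iz$ and the derivatives of $U_\pm$ are smaller than $\e t^{-1/2}$ by a power of $t$. So $\Gamma\le C\e^2$ with an absolute constant.

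Otherwise we follow the ray backward, until either $t=T_*$ or $\rho_+=2t^\beta$. At that point $\Gamma\le C\e^2$ with an absolute constant, by Step 1 or by the previous case. By Proposition~\ref{p:ray}, the change of $\Gamma$ along the ray is $O(\e^2T_*^{-\beta/50})$. This is at most $\e^2$ if $\e$ is small.

So \eqref{boot} holds globally. The bounds in Theorem~\ref{t:global} follow from it, together with \eqref{HN} and Lemmas~\ref{l:zeta} and~\ref{l:exp}.

\medskip
\textbf{Step 4: Asymptotics.} The limits along rays exist by Proposition~\ref{p:ray}. By \eqref{zA} and \eqref{run}, $\nu+\frac i4\log T$ converges to a number of the form $\frac\pi8-i\mu_\infty$, with an error $O(\mu\varsigma)$. The size of $\mu_\infty$ is given by \eqref{nu}. We substitute this in \eqref{zA}, and note that $\eta=2\Re z+O^*(\e t^{-1+\beta})$ when $\rho_+\le t^\beta$. This proves Theorem~\ref{t:front}. \qed

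\appendix

\section{Water waves related estimates}

We use the following Coifman--Meyer type bound, see \cite[Appendix A]{IT} and \cite{HIT}:
\begin{equation}\label{com}
\|[\P,Y]\partial_x^lg\|_{L^2}\lesssim\|\partial_x^lY\|_{L^2}\|g\|_{BMO},\qquad l=1,2 .
\end{equation}
By the Leibniz rule it also gives $\|\partial_x[\P,Y]g\|_{L^2}\lesssim\|Y_x\|_{L^2}\|g\|_{L^\infty}$, and we refer to this bound as \eqref{com} as well.

\begin{lemma}\label{l:exp}
a) For small $\eta$, the operator $\Theta+H$ maps $H^{-2}$ into $H^2$, with norm $O(\|\eta\|_{W^{C,\infty}})$. It equals $-[\eta,H]|D|$ up to an operator of norm $O(\|\eta\|_{W^{C,\infty}}^2)$. Its projected linear part is the regular operator $r\mapsto2\P(\eta\,\bP r_x)$.

b) Let $h$ be one of $\theta_x$, $\nabla\varphi$, $V$, $a$, $D_ta$, $(\partial_t-\Lambda)U$. For $l=1,2,3$, let $h_l$ be the part of $h$ of order at least $l$ in $U$. If $\|U\|_{W^{n+C,\infty}}$ is small, then
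\[
\|h_l\|_{W^{n,\infty}}\lesssim\|U\|^l_{W^{n+C,\infty}},\qquad
\|h_l\|_{W^{n,p}}\lesssim\|U\|^{l-1}_{W^{n+C,\infty}}\|U\|_{W^{n+C,p}},\quad 2\le p<\infty .
\]
The second bound also holds for $\theta+H\psi$, $n_1$, $n_2$ and their projections.
\end{lemma}

Under \eqref{boot} and \eqref{HN}, taking $p=1/\delta$ shows that this last group of functions obeys the first bound with a loss $\jb t^{C\delta}$.

\begin{proof}
Let $\Delta\eta=(\eta(x)-\eta(x'))/(x-x')$. We take the imaginary part of Cauchy's formula for $f$ on the surface, and integrate by parts. This gives
\begin{align*}
\theta+H\psi&=-\frac1\pi\Re\int\log(1+i\Delta\eta)\,(\psi_x+i\theta_x)(x')\,dx'\\
&=[\eta,H]\theta_x+\Re\,\mathcal K(\psi_x+i\theta_x).
\end{align*}
The kernel of $\mathcal K$ and its derivatives are $O(\|\eta\|^2_{W^{C,\infty}}\jb{x-x'}^{-2})$. In $[\eta,H]$, the frequency of $\eta$ dominates those of the input and the output. So $[\eta,H]\partial_x$ and $\mathcal K\partial_x$ are smoothing, and (a) follows from a Neumann series.

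For (b) we differentiate the identity. We then sum the series in $W^{n,p}$, and in the space of functions $g$ with $g,Hg\in W^{n,\infty}$. In the latter space there is no loss, because each Hilbert transform which acts on a product comes with a derivative. This proves the bounds for $\theta_x$ and $H\theta_x$, and hence for $(\partial_t-\Lambda)U$. The remaining functions are obtained from these by local operations and by time derivatives, which are given by \eqref{ww}.
\end{proof}

\begin{lemma}\label{l:energy}
The data \eqref{data} generate a local solution. It can be continued for as long as \eqref{boot} holds, and it satisfies \eqref{HN}.
\end{lemma}

\begin{proof}
We recall the results of \cite[Theorem 1 and Section 4]{IT}. Let $\alpha\mapsto\alpha+W$ be the conformal parametrization of the surface, and let $Q$ and $\mathsf R$ be the traces of $f$ and $f'$ in this parametrization. Put
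\[
\mathsf E_n=\|\partial_\alpha^n(W_\alpha,\mathsf R)\|^2_{L^2\times\dot H^{1/2}},\qquad n\ge0 .
\]
Let $\mathsf E_{-1}\approx\|(W,Q)\|^2_{L^2\times\dot H^{1/2}}$ be the conserved energy. The control norms of \cite{IT} are bounded by $\mathsf A=\|(W,\mathsf R)\|_{W^{3,\infty}}$.

The problem is locally well-posed when $\mathsf E_{-1},\dots,\mathsf E_n$ are finite for some $n\ge1$, and the solution continues for as long as $\mathsf A\ll1$. In this regime there are functionals $\mathsf E_n^{(3)}$ such that
\[
\mathsf E_n^{(3)}=(1+O(\mathsf A))\mathsf E_n+O(\mathsf A)\mathsf E_{n-1},\qquad
\frac d{dt}\mathsf E_n^{(3)}\lesssim\mathsf A^2(\mathsf E_n+\mathsf E_{n-1}).
\]
The Sobolev norms in the two parametrizations are comparable by the chain rule, and the equation for $\psi$ shows that it stays in $L^2$. So it remains to check that $\mathsf A\lesssim\|U\|_{W^{K,\infty}}$.

We have $\Im W=\eta(\alpha+\Re W)$. The operator $\partial_\alpha\P$ loses exactly one derivative in H\"older spaces, so a continuity argument gives $\|W_\alpha\|_{W^{4,\infty}}\lesssim\|\eta\|_{W^{6,\infty}}$. The bound for $\mathsf R$ then follows from Lemma~\ref{l:exp}. Finally,
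\[
W=2i\P\eta+2i\P\big(\eta(\alpha+\Re W)-\eta\big).
\]
The first term is $U_++U_-$. The second is bounded in $W^{1,4}\subset L^\infty$ by $\|\eta\|_{W^{2,4}}\|W\|_{W^{1,\infty}}$. The norm $\|\eta\|_{W^{2,4}}$ is small, by the conservation of energy and \eqref{boot}, so this term can be absorbed.
\end{proof}

\end{document}
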